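\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\PGL}{\mathbf{PGL}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\QI}{\mathcal{QI}}
\newcommand{\e}{\varepsilon}
\newcommand{\se}{\subseteq}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Quasi-isometries of universal lattices}
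\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the universal lattices $\SL_n(\Z[t_1,\dots,t_k])$, with $n\geq 3$ and $k\geq 1$, are quasi-isometrically rigid, and that each of their quasi-isometries is a finite distance from an automorphism. More generally, let $R$ be any finitely generated normal domain of characteristic zero and Krull dimension at least two. For all $n$ beyond an explicit bound, the elementary group $\E_n(R)$ is quasi-isometrically rigid, and its quasi-isometry group is its abstract commensurator.
\end{abstract}

\section{Introduction}

In what follows, $R$ is a finitely generated, integrally closed domain of characteristic zero that contains an element transcendental over $\Q$. The last condition says that $R$ has Krull dimension at least two. We write $K$ for the fraction field of $R$, and $F$ for the algebraic closure of $\Q$ in $K$. Then $F$ is a number field, and its ring of integers $\cO$ lies in $R$.

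The matrix units are denoted $E_{ij}$, and $e_{ij}(f)=1+fE_{ij}$ for $i\neq j$. The matrices $e_{ij}(f)$ with $f\in R$ generate the \emph{elementary group} $\E_n(R)\leq\SL_n(R)$. We always take $n\geq3$, so that $\E_n(R)$ is finitely generated.

\subsection{Commensurators}

A \emph{commensuration} between two groups is an isomorphism between finite index subgroups. The self-commensurations of a group $\Gamma$, identified when they agree on a finite index subgroup, form the \emph{abstract commensurator} $\Comm(\Gamma)$.

Let $R'$ be a second ring as above, with fraction field $K'$. A commensuration from $\E_n(R)$ to $\E_n(R')$ is \emph{standard} if it has the form
$$g\mapsto a\,\sigma(g)^\e\,a^{-1}$$
where $\sigma:R\to R'$ is a ring isomorphism applied to the entries of $g$, the map $\e$ is the identity or the inverse transpose, and $a\in\PGL_n(K')$.

\subsection{Quasi-isometries}

Finitely generated groups carry left-invariant word metrics. A map $\phi:\Gamma\to\Gamma'$ is an $(L,C)$ \emph{quasi-isometry} if its image is $C$-dense and
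$$L^{-1}\operatorname{dist}(g,h)-C\leq\operatorname{dist}\big(\phi(g),\phi(h)\big)\leq L\operatorname{dist}(g,h)+C$$
for all $g,h\in\Gamma$. Two maps are \emph{equivalent} if they are a finite distance apart in the $\sup$-norm on their common domain. The equivalence classes of quasi-isometries $\Gamma\to\Gamma$ form the group $\QI(\Gamma)$, and there is a natural homomorphism $\Comm(\Gamma)\to\QI(\Gamma)$.

\subsection{Main result}

Let $s(R)$ be the least number of prime divisors at infinity in a normal projective compactification of the affine variety $\Spec(R\otimes\Q)$. We call the pair $(n,R)$ \emph{admissible} if
$$n\geq3\qquad\text{and}\qquad n\,[F:\Q]>2\,s(R)$$
Every $R$ is admissible for all large $n$. A polynomial ring over a ring of $S$-integers has $s(R)=1$, so it is admissible for every $n\geq3$. The ring $\Z[t,t^{-1}]$ is admissible for $n\geq5$.

\begin{thm}\label{t:a}
Suppose $(n,R)$ and $(n',R')$ are admissible and that $\phi:\E_n(R)\to\E_{n'}(R')$ is a quasi-isometry. Then $n=n'$, the rings $R$ and $R'$ are isomorphic, and $\phi$ is equivalent to a standard commensuration. In particular,
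$$\QI(\E_n(R))\cong\Comm(\E_n(R))$$
\end{thm}

\begin{thm}\label{t:b}
Suppose $(n,R)$ is admissible and that $\Lambda$ is a finitely generated group quasi-isometric to $\E_n(R)$. Then some finite index subgroup of $\Lambda$ has a homomorphism to $\E_n(R)$ with finite kernel and with image of finite index.
\end{thm}

\subsection{Quasi-isometry groups of universal lattices}

The groups $\SL_n(\Z[t_1,\dots,t_k])$ are known as \emph{universal lattices}; see \cite{Sh}. Suslin proved that they coincide with their elementary subgroups when $n\geq3$ \cite{Su}. For these groups the answer is complete.

\begin{thm}\label{t:c}
Let $n\geq3$, $k\geq1$, and $R=\Z[t_1,\dots,t_k]$. Every quasi-isometry of $\SL_n(R)$ is equivalent to an automorphism, and
$$\QI(\SL_n(R))\cong\big(\GL_n(R)/\{\pm1\}\big)\rtimes\big(\Aut(R)\times\Z/2\Z\big)$$
The conclusion of Theorem~\ref{t:b} holds for $\SL_n(R)$, and two such groups are quasi-isometric only if they have the same $n$ and the same $k$.
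\end{thm}

\subsection{Earlier work}

The rings of Krull dimension one that we have excluded are the rings of $S$-integers. For those, the quasi-isometries of non-cocompact $S$-arithmetic groups were determined by Schwartz, Farb--Schwartz, Eskin, Taback, and Wortman (\cite{S1}, \cite{FS}, \cite{S2}, \cite{Es}, \cite{Ta}, \cite{W1}). The last case in characteristic zero was settled in \cite{W2}. Each of these proofs extends a quasi-isometry to a product of symmetric spaces and locally finite buildings on which the group acts properly.

There is no such action for $\E_n(R)$, since it contains free abelian groups of every rank. Its finiteness properties can also be poor: $\SL_3(\Z[t])$ is not finitely presented \cite{KM}, and $\SL_n(\Z[t])$ is not of type $FP_{n-1}$ \cite{BMW}. Superrigidity for \emph{homomorphisms} of such groups was proved by Shenfeld \cite{She} and Rapinchuk \cite{Ra}. We know of no earlier description of the quasi-isometries of any group covered by Theorem~\ref{t:a}.

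The inequality $n[F:\Q]>2s(R)$ is used only in Lemma~\ref{l:count}. We do not know whether the theorems hold without it, and we prove nothing in positive characteristic.

\subsection{Outline of the proof and the paper}

Let $\Gamma=\E_n(R)$. The main step, Proposition~\ref{p:class}, is to find a class in $H^*(\Gamma;\Q\Gamma)$ whose stabilizer is commensurable with the arithmetic group $\SL_n(\cO)$. For $R=\Z[t]$ it comes from the orientation class of the symmetric space for $\SL_n(\Z)$. The cusps of that space become invisible in $\Gamma$, because they lie in unipotent groups of infinite rank.

Section~\ref{s:2} deduces the theorems from this proposition. A quasi-isometry carries the stabilizer of our class close to a subgroup. The idea behind that step is Kleiner's notion of a mobility set, as presented by Margolis in \cite[Section 6]{Mg}. Eskin's theorem then makes the quasi-isometry algebraic on each coset of $\SL_n(\cO)$, and the Steinberg relations assemble the pieces into a ring isomorphism.

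Section~\ref{s:3} constructs the class and is independent of Sections~\ref{s:sub}--\ref{s:end}. It uses the action of $\Gamma$ on a product of locally infinite buildings, as in \cite{AS} and \cite{BMW}. We compare this product with a Tits building by means of degrees of subspaces, following Quillen's method for curves \cite{Gr}.

\section{Proofs of the theorems}\label{s:2}

Let $(n,R)$ and $(n',R')$ be admissible, and put
$$\Gamma=\E_n(R)\qquad\quad\Gamma'=\E_{n'}(R')\qquad\quad H=\SL_n(\cO)$$
Elementary matrices generate $H$ \cite{BMS}, so $H\leq\Gamma$. We give $\Gamma'$ a word metric for which the inverse transpose is an isometry.

Fix $L$ and $C$, and let $\Phi$ be the set of $(L,C)$ quasi-isometries $\phi:\Gamma\to\Gamma'$ with $\phi(1)=1$. Every quasi-isometry is equivalent to a member of such a set. If $\phi\in\Phi$ and $\gamma\in\Gamma$, then $\Phi$ also contains the map
$$\phi_\gamma(g)=\phi(\gamma)^{-1}\phi(\gamma g)$$

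\subsection{Coarse cohomology}\label{s:coarse}

For a rational vector space $U$, let $C^j(\Gamma;U)$ be the space of functions $\Gamma^{j+1}\to U$ that, for each $r$, are nonzero on only finitely many tuples of diameter at most $r$. Sending $c$ to the function $z\mapsto\sum_g g\otimes c(g^{-1}z)$ identifies $C^*(\Gamma;U)$ with the homogeneous cochain complex for $H^*(\Gamma;\Q\Gamma\otimes U)$. Translating cochains by $\Gamma$ on the left corresponds to the action of $\Gamma$ by right multiplication on $\Q\Gamma$.

A quasi-isometry $\phi$ pulls back such cochains. Equivalent quasi-isometries induce the same map $\phi^*$ on cohomology, by the usual prism homotopy; see \cite[Chapter 5]{Ro}.

Let $H^*_r(\Gamma)$ be the cohomology of the complex of finitely supported rational functions on tuples of diameter at most $r$. Restriction gives an equivariant map $H^*(\Gamma;\Q\Gamma)\to H^*_r(\Gamma)$, written $\xi\mapsto\xi|_r$. The following is proved in Section~\ref{s:3}.

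\begin{prop}\label{p:class}
There are integers $d$ and $r$, and a class $\xi\in H^d(\Gamma;\Q\Gamma)$, such that $\xi$ and $\xi|_r$ have the same stabilizer in $\Gamma$, and this stabilizer is commensurable with $H$.
\end{prop}

\subsection{The image of $H$ is close to a subgroup}\label{s:sub}

\begin{lemma}\label{l:sub}
There is a finite collection $\mathcal H$ of subgroups of $\Gamma'$ such that, for every $\phi\in\Phi$, the set $\phi(H)$ is a finite Hausdorff distance from a member of $\mathcal H$.
\end{lemma}

\begin{proof}
Call a family of quasi-isometries \emph{bounded} if its members have common constants and send $1$ into a common finite set. A finitely supported function on tuples has only finitely many pullbacks under a bounded family, because the pullbacks are supported in a fixed finite set and take values in a fixed finite set.

Take $\xi$ and $r$ from Proposition~\ref{p:class}, and let $H_\xi$ be the stabilizer of $\xi$. For each $\phi\in\Phi$ choose a quasi-inverse $\psi$, in such a way that the maps $\psi$ form a bounded family. Put $r'=Lr+C$ and
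$$\xi'=(\psi^*\xi)|_{r'}\in H^d_{r'}(\Gamma')$$
Then $\phi^*\xi'=\xi|_r$. The class $\xi'$ is computed from the restriction of a cocycle for $\xi$ to tuples of bounded diameter, so only finitely many classes $\xi'$ occur as $\phi$ varies. Let $\mathcal H$ consist of their stabilizers.

Fix $\phi$, and let $H'$ be the stabilizer of $\xi'$. We identify group elements with the left translations that they define. For $h\in H_\xi$ we have
$$\phi(h)^{-1}\xi'=\big((h^{-1}\circ\psi\circ\phi(h))^*\xi\big)\big|_{r'}$$
The maps $h^{-1}\circ\psi\circ\phi(h)$ form a bounded family, so the left side takes finitely many values. Hence $\phi(H_\xi)$ lies in finitely many cosets $H'g$, and therefore in a metric neighborhood of $H'$.

Likewise, for $h'\in H'$ the classes
$$\psi(h')^{-1}(\xi|_r)=(h'^{-1}\circ\phi\circ\psi(h'))^*\xi'$$
form a finite set. The stabilizer of $\xi|_r$ is $H_\xi$, so $\psi(H')$ lies in a metric neighborhood of $H_\xi$. Thus $\phi(H_\xi)$ and $H'$ are a finite Hausdorff distance apart. So are $H_\xi$ and $H$.
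\end{proof}

\subsection{Restricting to cosets of $H$}

We use two rigidity theorems for $H=\SL_n(\cO)$, $n\geq3$.

\begin{quote}
(E) \emph{Any quasi-isometry from $H$ to a finitely generated, virtually torsion-free group is equivalent to a commensuration.} This is due to Eskin \cite{Es}; see also \cite[Corollary 1.2(i)]{W1}.

\medskip
(M) \emph{Any finite-dimensional complex representation of a finite index subgroup of $H$ agrees, on a smaller finite index subgroup, with an algebraic representation of $\prod_{\iota:F\to\C}\SL_n(\C)$.} See \cite[Section 16]{BMS} and \cite[Chapter VIII]{Ma}.
\end{quote}

\begin{lemma}\label{l:equal}
Equivalent homomorphisms $\alpha$ and $\beta$ from a group into a finitely generated group agree on a finite index subgroup.
\end{lemma}

\begin{proof}
The function $h\mapsto\alpha(h)^{-1}\beta(h)$ has finite image, and its fibers are the right cosets of the subgroup on which $\alpha=\beta$.
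\end{proof}

\begin{lemma}\label{l:coset}
We have $n=n'$. Given $\phi\in\Phi$ and $\gamma\in\Gamma$, there are $a(\gamma)\in\PGL_n(K')$, a field embedding $\iota_\gamma:F\to K'$, and a map $\e_\gamma$ equal to the identity or the inverse transpose, such that
$$\alpha_\gamma(h)=a(\gamma)\,\iota_\gamma(h)^{\e_\gamma}\,a(\gamma)^{-1}$$
maps a finite index subgroup of $H$ into $\Gamma'$ and is equivalent there to $h\mapsto\phi(\gamma h)$. The group $\alpha_1(H)$ is commensurable with a member of $\mathcal H$.
\end{lemma}

\begin{proof}
Let $H'\in\mathcal H$ be a finite Hausdorff distance from $\phi_\gamma(H)$. Moving points a bounded distance turns $\phi_\gamma|_H$ into a coarse equivalence $H\to H'$. As $H$ is finitely generated, so is $H'$, and this map is a quasi-isometry for their own word metrics. The group $H'$ is virtually torsion-free by Selberg's lemma. By (E), the map $\phi_\gamma|_H$ is equivalent to a commensuration $\beta$ from $H$ to $H'$. The homomorphism $\alpha_\gamma=\phi(\gamma)\beta\phi(\gamma)^{-1}$ is then injective and equivalent to $h\mapsto\phi(\gamma h)$.

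Embed $K'$ in $\C$ and apply (M). A nontrivial representation of a product of copies of $\SL_n(\C)$ has dimension at least $n$, so $n'\geq n$. The same argument for a quasi-inverse gives $n\geq n'$. In dimension $n$, the only nontrivial representations are the standard representation of one factor and its dual. This gives the formula for $\alpha_\gamma$, with $\iota_\gamma$ and $a(\gamma)$ defined over $\C$.

The traces of $\alpha_\gamma$ lie in $K'$, and $e_{12}(x)e_{21}(y)$ has trace $2+xy$. Hence $\iota_\gamma(F)\se K'$. The linear equations $\alpha_\gamma(h)a=a\,\iota_\gamma(h)^{\e_\gamma}$ now have coefficients in $K'$ and a one-dimensional space of solutions. So $a(\gamma)$ lies in $\PGL_n(K')$, and it is uniquely determined by these equations.
\end{proof}

\subsection{Recovering the ring}

Fix $\phi\in\Phi$. We compare the homomorphisms attached to neighboring cosets.

\begin{lemma}\label{l:neighbor}
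Neither $\iota_\gamma$ nor $\e_\gamma$ depends on $\gamma$. If $\e_\gamma$ is the identity, then
$$a(\gamma e_{ij}(f))\in a(\gamma)\,e_{ij}(K')$$
for all $\gamma\in\Gamma$, $f\in R$, and $i\neq j$.
\end{lemma}

\begin{proof}
Let $\gamma'=\gamma e_{ij}(f)$. After reordering the coordinates, we may assume that $(i,j)=(1,n)$. Every upper unitriangular $u\in H$ commutes with $e_{1n}(f)$, so $\gamma'u=\gamma u\,e_{1n}(f)$ is a bounded distance from $\gamma u$. By Lemma~\ref{l:equal}, the maps $\alpha_\gamma$ and $\alpha_{\gamma'}$ agree on a finite index subgroup of the upper unitriangular group. Taking logarithms, the corresponding maps of Lie algebras agree on all strictly upper triangular matrices over $F$.

The images of $E_{12}$ and $E_{23}$, multiplied in that order, have nonzero product exactly when $\e_\gamma$ is the identity. Thus $\e_\gamma=\e_{\gamma'}$. The image of $xE_{12}$ is $\iota_\gamma(x)$ times the image of $E_{12}$. Thus $\iota_\gamma=\iota_{\gamma'}$. Elementary matrices generate $\Gamma$, so the first claim follows.

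If $\e_\gamma$ is the identity, then $a(\gamma)^{-1}a(\gamma')$ commutes with all strictly upper triangular matrices. Any matrix with that property is a linear combination of $1$ and $E_{1n}$.
\end{proof}

Write $\iota=\iota_\gamma$, and let $\Phi^+$ be the set of $\phi\in\Phi$ for which $\e_\gamma$ is the identity. Composing with the inverse transpose of $\Gamma'$ interchanges $\Phi^+$ and $\Phi-\Phi^+$, so it suffices to study $\Phi^+$.

\begin{lemma}\label{l:ring}
For $\phi\in\Phi^+$ there is an injective ring homomorphism $\sigma:R\to K'$, equal to $\iota$ on $\cO$, such that $a(\gamma)=a(1)\sigma(\gamma)$ for all $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
Define $\sigma_{ij}(\gamma,f)\in K'$ by
$$a(\gamma e_{ij}(f))=a(\gamma)\,e_{ij}\big(\sigma_{ij}(\gamma,f)\big)$$
Suppose $\{k,l\}\neq\{i,j\}$. There is a relation
$$e_{ij}(f)\,e_{kl}(g)=e_{kl}(g)\,e_{ij}(f)\,z$$
in which $z$ is trivial or is an elementary matrix in a third position. Compute $a(\gamma)^{-1}a(\gamma e_{ij}(f)e_{kl}(g))$ one factor at a time along each side of this relation. Both answers are unipotent matrices, so they are equal as matrices. Their $(i,j)$ entries give
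$$\sigma_{ij}(\gamma,f)=\sigma_{ij}(\gamma e_{kl}(g),f)$$
Since $n\geq3$, the groups $e_{kl}(R)$ with $\{k,l\}\neq\{i,j\}$ generate $\Gamma$. So $\sigma_{ij}(\gamma,f)=\sigma_{ij}(f)$ is independent of $\gamma$.

It follows that $\gamma\mapsto a(1)^{-1}a(\gamma)$ is a homomorphism sending $e_{ij}(f)$ to $e_{ij}(\sigma_{ij}(f))$. Each $\sigma_{ij}$ is therefore additive, and $\sigma_{ik}(fg)=\sigma_{ij}(f)\sigma_{jk}(g)$ for distinct $i,j,k$.

For $h_0\in H$, the maps $h\mapsto\phi(h_0h)$ and $h\mapsto\phi(h_0hh_0^{-1})$ are equivalent. By Lemma~\ref{l:equal}, $a(h_0)=a(1)\iota(h_0)$. Hence $\sigma_{ij}=\iota$ on $\cO$, and in particular $\sigma_{ij}(1)=1$. Setting $f=1$ or $g=1$ above, we see that the $\sigma_{ij}$ are all equal to a single ring homomorphism $\sigma$.

Suppose $\sigma(f)=0$, and let $e=e_{12}(f)$. Then $\alpha_e=\alpha_1$, so $h\mapsto\phi(eh)$ and $h\mapsto\phi(h)$ are equivalent on $H$. Since $\phi$ is a quasi-isometry, the set $\{h^{-1}eh\mid h\in H\}$ is finite. Thus $e$ commutes with a finite index subgroup of $H$. This makes $e$ scalar, so $f=0$.
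\end{proof}

We call $(a,\sigma)=(a(1),\sigma)$ the \emph{data} of $\phi$. Directly from the definitions, $\phi_\gamma$ lies in $\Phi^+$ and has data
\begin{equation}\label{e:data}
\big(\phi(\gamma)^{-1}a\,\sigma(\gamma)\,,\ \sigma\big)
\end{equation}

\subsection{Finiteness of the data}

We have not yet bounded the distance between $\phi$ and $\alpha_\gamma$ uniformly in $\gamma$. The next lemma takes the place of such a bound.

\begin{lemma}\label{l:finite}
The members of $\Phi^+$ have only finitely many different data.
\end{lemma}

\begin{proof}
There are finitely many embeddings $\iota:F\to K'$, so we fix one and consider only the $\phi$ that give rise to it. Let $F_1=\iota(F)$ and $P=\PGL_n(F_1)$.

The $\Q$-span of any finite index subgroup of $\alpha_1(H)$ is $aM_n(F_1)a^{-1}$. By the Skolem--Noether theorem, the normalizer of $M_n(F_1)$ in $\PGL_n(K')$ is $P$. So the commensurability class of $\alpha_1(H)$ determines the coset $aP$. Since $\mathcal H$ is finite, only finitely many cosets $aP$ occur.

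Choose a finite generating set of the ring $R$. Let $\Sigma\se\Gamma$ consist of $1$ and all the matrices $e_{ij}(f)$ and $e_{ij}(f^2)$, where $f$ is a generator that is not in $F$. For $\delta\in\Sigma$ there are finitely many possibilities for $\phi(\delta)$. Applying the previous paragraph to $\phi_\delta$ and using (\ref{e:data}), we find that the tuple of cosets
$$\big(a\,\sigma(\delta)P\big)_{\delta\in\Sigma}$$
takes finitely many values. We will show that this tuple determines $(a,\sigma)$.

Suppose $(a',\sigma')$ gives the same tuple. Then $c=a^{-1}a'$ lies in $P$, and
\begin{equation}\label{e:cosets}
c\,e_{ij}(\sigma'(f))P=e_{ij}(\sigma(f))P
\end{equation}
whenever $e_{ij}(f)\in\Sigma-\{1\}$. Both $\sigma(f)$ and $\sigma'(f)$ are transcendental, since $\sigma$ and $\sigma'$ are injective. For transcendental $y\in K'$ and $N\in M_n(F_1)$, the matrix
$$e_{ij}(y)Ne_{ij}(-y)=N+y(E_{ij}N-NE_{ij})-y^2E_{ij}NE_{ij}$$
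lies in $M_n(F_1)$ exactly when $N$ commutes with $E_{ij}$. So the intersection of $M_n(F_1)$ with its conjugate by $e_{ij}(y)$ is the centralizer of $E_{ij}$ in $M_n(F_1)$. By (\ref{e:cosets}), $c$ normalizes this centralizer. It therefore normalizes the double centralizer $F_1+F_1E_{ij}$, and so $cE_{ij}c^{-1}=\lambda_{ij}E_{ij}$ for some $\lambda_{ij}\in F_1^\times$.

Now (\ref{e:cosets}) says that $\lambda_{ij}\sigma'(f)-\sigma(f)\in F_1$. As $\sigma'(f)\notin F_1$, the $\lambda_{ij}$ are all equal. Since $\lambda_{13}=\lambda_{12}\lambda_{23}$, they equal $1$, and so $c=1$.

Finally, let $f$ be a generator outside $F$. We have $\sigma'(f)=\sigma(f)+\mu$ with $\mu\in F_1$, and $\sigma'(f^2)-\sigma(f^2)=2\mu\sigma(f)+\mu^2$ also lies in $F_1$. Hence $\mu=0$. On generators that lie in $F$, both $\sigma$ and $\sigma'$ agree with $\iota$. Thus $\sigma=\sigma'$.
\end{proof}

\subsection{Conclusion of the proofs}\label{s:end}

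If $\Gamma_1\leq\E_n(R)$ has finite index, then
\begin{equation}\label{e:ideal}
e_{ij}(I)\se\Gamma_1\quad\text{for all $i\neq j$ and some ideal $I\se R$ of finite index.}
\end{equation}
Indeed, let $I$ be the set of $f$ for which every $e_{ij}(f)$ lies in the normal core of $\Gamma_1$. The commutator relations show that $I$ is an ideal.

\begin{proof}[Proof of Theorem~\ref{t:a}]
We know that $n=n'$, and we may assume that $\phi\in\Phi^+$. Let $(a,\sigma)$ be its data, and define an injective homomorphism $\theta:\Gamma\to\SL_n(K')$ by $\theta(\gamma)=a\sigma(\gamma)a^{-1}$. By (\ref{e:data}) and Lemma~\ref{l:finite}, the set
$$\{\,\phi(\gamma)^{-1}\theta(\gamma)\mid\gamma\in\Gamma\,\}\se\SL_n(K')$$
has finite image in $\PGL_n(K')$, so it is finite. Thus $\theta(\Gamma)$ lies in finitely many cosets of $\Gamma'$, and $\Gamma_1=\theta^{-1}(\Gamma')$ has finite index in $\Gamma$. On $\Gamma_1$ the maps $\theta$ and $\phi$ are equivalent. Hence $\theta(\Gamma_1)$ is coarsely dense in $\Gamma'$, which means that it has finite index.

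It remains to see that $\sigma(R)=R'$. Take a nonzero $c$ in the ideal given by (\ref{e:ideal}). For $f\in R$, the matrix $e_{12}(c)e_{21}(cf)\in\Gamma_1$ has trace $2+c^2f$. Therefore $\sigma(c)^2\sigma(R)\se R'$. Since $R'$ is Noetherian, $\sigma(R)$ is integral over $R'$. Since $R'$ is integrally closed, $\sigma(R)\se R'$. Conversely, the traces of $\theta(\Gamma_1)$ lie in $\sigma(R)$, so $c'^2R'\se\sigma(R)$ for some nonzero $c'\in R'$. The same reasoning gives $R'\se\sigma(R)$.

So $\theta|_{\Gamma_1}$ is a standard commensuration. In particular $\Comm(\Gamma)\to\QI(\Gamma)$ is surjective. It is injective by Lemma~\ref{l:equal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:b}]
Take $\Gamma'=\Gamma$. We have just seen that the data of $\phi\in\Phi^+$ determine its class in $\QI(\Gamma)$. By Lemma~\ref{l:finite}, the image $\mathcal F$ of $\Phi$ in $\QI(\Gamma)$ is finite, for any choice of $L$ and $C$.

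Let $q:\Lambda\to\Gamma$ be a quasi-isometry with quasi-inverse $\bar q$, both sending $1$ to $1$. The maps $q\circ\lambda\circ\bar q$, for $\lambda\in\Lambda$, have common constants and define a homomorphism $\rho:\Lambda\to\QI(\Gamma)$. Let $j:\Gamma\to\QI(\Gamma)$ be given by left translation. The kernel of $j$ consists of matrices with finite conjugacy class. These are scalar, so the kernel is finite.

For suitable $L$ and $C$, all of the maps $q(\lambda)^{-1}\circ q\circ\lambda\circ\bar q$ lie in $\Phi$. Hence
$$\rho(\lambda)\in j(q(\lambda))\,\mathcal F\qquad\text{for all }\lambda\in\Lambda$$
Since $j\circ q$ has finite fibers, $\rho$ has finite kernel. Also $\Gamma=q(\Lambda)B$ for some finite set $B$, so
$$\rho(\Lambda)\se j(\Gamma)\mathcal F\qquad\text{and}\qquad j(\Gamma)\se\rho(\Lambda)\mathcal F^{-1}j(B)$$
Thus $\rho(\Lambda)$ and $j(\Gamma)$ are commensurable. The theorem follows because $j$ is injective on a torsion-free finite index subgroup of $\Gamma$.
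\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:c}]
Here $\Gamma=\SL_n(R)$ by \cite{Su}. The compactification $\mathbb P^k$ shows that $s(R)=1$, so Theorems~\ref{t:a} and~\ref{t:b} apply. They give the last sentence of the theorem, since $R$ has Krull dimension $k+1$.

Consider a standard self-commensuration of $\Gamma$. Both $\sigma$ and $\e$ preserve $\Gamma$, so $\Gamma_1=\Gamma\cap a^{-1}\Gamma a$ has finite index in $\Gamma$. As $R$ is a unique factorization domain, we may represent $a$ by a matrix over $R$ whose entries have no common prime factor.

Suppose a prime element $\pi$ divides $\det a$, and let $\kappa$ be the fraction field of $R/(\pi)$. The kernel of $a$ on $\kappa^n$ is a proper nonzero subspace that is invariant under $\Gamma_1$. Since $k\geq1$, the ring $R/(\pi)$ is infinite, so the ideal in (\ref{e:ideal}) is not contained in $(\pi)$. The kernel is therefore invariant under every $E_{ij}$ with $i\neq j$, which is impossible. Hence $a\in\GL_n(R)$.

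So the semidirect product in the statement, which acts on $\Gamma$ by automorphisms, surjects onto $\QI(\Gamma)$. An element of the kernel is the identity on a finite index subgroup, by Lemma~\ref{l:equal}. Restricting to $\SL_n(\Z)$ and arguing as in Lemma~\ref{l:neighbor}, we see that $\e$ is trivial, and then that $a$ is scalar. Finally $\sigma$ fixes a nonzero ideal pointwise by (\ref{e:ideal}), so $\sigma$ is trivial.
\end{proof}

\section{A cohomology class with arithmetic stabilizer}\label{s:3}

This section proves Proposition~\ref{p:class}.

\begin{notation}
Fix a normal projective compactification $V$ of $\Spec(R\otimes\Q)$ whose set $S$ of prime divisors at infinity has $s=s(R)$ elements. We identify each prime divisor of $V$ with its valuation $v:K^\times\to\Z$. Let $m_v$ be its degree in a fixed projective embedding, so that $m_v$ is a positive integer and
$$\sum_v m_v\,v(f)=0\qquad\text{for all }f\in K^\times$$
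By normality, the functions with no poles outside $S$ form $R\otimes\Q$, and those with no poles at all form $F$. In particular $S\neq\emptyset$.

The ring $R\cap F$ contains $\cO$, so it is the ring $\cO_T$ of elements integral away from some set $T$ of finite places of $F$. Reducing $R\otimes\Q$ modulo a maximal ideal embeds $\cO_T$ in a finitely generated subring of a number field, so $T$ is finite. If $F$ has $r_1$ real and $r_2$ complex places, we put
$$d=r_1\Big(\frac{n(n+1)}2-1\Big)+r_2(n^2-1)+|T|(n-1)$$
This is the dimension of the product of symmetric spaces and buildings associated with $\SL_n(\cO_T)$.
\end{notation}

\subsection{Norms and degrees}

A \emph{$v$-norm} on a finite-dimensional $K$-vector space is a function $x$ with values in $\R\cup\{\infty\}$ that, for some basis $(b_i)$ and real numbers $x(b_i)$, has the form
$$x\Big(\sum c_ib_i\Big)=\min_i\big(v(c_i)+x(b_i)\big)$$
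Such a basis \emph{splits} $x$. Any two $v$-norms are split by a common basis, and any $v$-norm is split by a basis adapted to a given flag; see \cite{Pa}. So $v$-norms pass to subspaces, quotients, and exterior powers. A common splitting basis shows the following.

\begin{quote}
$(*)$ If a linear bijection $g$ satisfies $x'(gw)\geq x(w)$ for all $w$, then the same inequality holds on top exterior powers. Equality there forces $g$ to be an isometry.
\end{quote}

The \emph{standard} $v$-norm on $K^n$ is $\min_iv(c_i)$. Let $X_v$ be the set of $v$-norms on $K^n$ that induce the standard norm on $\bigwedge^nK^n$. This is the Euclidean building for $\SL_n(K)$ and $v$. The group $\Gamma$ acts, preserving types, on the contractible complex
$$X=\prod_{v\in S}X_v$$
For $x\in X$ and $v\notin S$, let $x_v$ be the standard $v$-norm, which $\Gamma$ fixes. Let $o\in X$ be the vertex whose coordinates are all standard.

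If $W$ is a subspace or subquotient of $K^n$, and $\omega$ spans its top exterior power, define
$$\deg_xW=\sum_vm_v\,x_v(\omega)$$
The sum is finite and independent of $\omega$. Degree is additive in short exact sequences, we have $\deg_{\gamma x}\gamma W=\deg_xW$ for $\gamma\in\Gamma$, and $\deg_x0=\deg_xK^n=0$. Applying $(*)$ to the map $W/(W\cap W')\to(W+W')/W'$ gives
\begin{equation}\label{e:super}
\deg_x(W+W')+\deg_x(W\cap W')\geq\deg_xW+\deg_xW'
\end{equation}

For a subspace $W$, scale $\omega$ so that one Pl\"ucker coordinate is $1$. Then every term of $\deg_oW$ is at most zero. So $\deg_oW\leq0$, with equality exactly when $W$ is defined over $F$.

A chamber of $X_v$ consists of the norms split by a basis $(b_i)$ of determinant one whose values $y_{v,i}=x_v(b_i)$ satisfy
$$y_{v,1}\geq\dots\geq y_{v,n}\geq y_{v,1}-1\qquad\text{and}\qquad\sum_iy_{v,i}=0$$
The coordinates $y_{v,i}$ are $\SL_n(K)$-invariant functions on $X_v$. We can choose the basis so that a subset of it spans a given subspace $W$. Hence, on each chamber of $X$,
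\begin{equation}\label{e:affine}
\deg_xW=(\text{an integer})+\sum_{v\in S}m_v\sum_{i\in I_v}y_{v,i}
\end{equation}
for some sets $I_v\se\{1,\dots,n\}$. Only finitely many functions of this form vanish somewhere on a chamber. We subdivide every chamber along their zero sets, and from now on a \emph{cell} of $X$ is a cell of this subdivision. The subdivision is $\Gamma$-invariant, the stabilizer $\Gamma_\cc$ of a cell $\cc$ fixes it pointwise, and the sign of $\deg_xW$ is constant on the interior of each cell.

For fixed $x$, the difference $\deg_xW-\deg_oW$ is bounded independently of $W$. By (\ref{e:affine}), the values of $\deg_x$ lie in finitely many cosets of $\Z$. So $\deg_x$ attains a maximum on the set of subspaces.

\subsection{Subspaces of nonnegative degree}

Let $\Delta$ be the Tits building of $K^n$, whose simplices are the flags of proper nonzero subspaces. For $x\in X$, let $\Delta_x$ be the full subcomplex on the subspaces $W$ with $\deg_xW\geq0$. It may be empty. We write $\Delta_\cc=\Delta_x$ when $x$ is interior to the cell $\cc$. Let
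$$A_x=\{\,g\in M_n(K)\mid x_v(gw)\geq x_v(w)\text{ for all $v$ and all }w\in K^n\,\}$$
The entries of elements of $A_x$ have poles only along $S$, and these are of bounded order. So $A_x$ is a finite-dimensional $F$-subalgebra of $M_n(R\otimes\Q)$. The characteristic polynomial of an element of $A_x$ has coefficients without poles, so they lie in $F$.

\begin{lemma}\label{l:dichotomy}
Suppose $\Delta_x$ is not contractible. Then $A_x$ is semisimple, and it contains $\ell$ nonzero orthogonal idempotents, where $\ell-1$ is the largest number of subspaces in a flag of $\Delta_x$.
\end{lemma}

\begin{proof}
Let $\mu\geq0$ be the maximum of $\deg=\deg_x$.

Suppose that $\mu>0$. Let $W_0$ be minimal among subspaces of degree $\mu$; it is a vertex of $\Delta_x$. For any vertex $W$ of $\Delta_x$, inequality (\ref{e:super}) gives $\deg(W+W_0)\geq\deg W\geq0$. If $W+W_0=K^n$, then (\ref{e:super}) gives $\deg(W\cap W_0)\geq\mu$. Minimality forces $W_0\se W$, and so $W=K^n$, which is false. Thus $W\mapsto W+W_0$ is an order-preserving self-map of $\Delta_x$, and the inclusions $W\se W+W_0\supseteq W_0$ contract $\Delta_x$. We conclude that $\mu=0$.

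By (\ref{e:super}), the set $\mathcal L$ of subspaces of degree zero is now closed under sums and intersections. Call its minimal nonzero members \emph{atoms}, and let $W_1$ be the sum of all the atoms. If $W_1\neq K^n$, then the inclusions $W\supseteq W\cap W_1\se W_1$ contract $\Delta_x$. So $W_1=K^n$, and therefore $K^n=L_1\oplus\dots\oplus L_\ell$ for some atoms $L_i$. The lattice $\mathcal L$ is modular, so every maximal flag in $\Delta_x$ has $\ell-1$ members.

Give $\bigoplus L_i$ the norms $\min_ix_v(w_i)$. The sum map to $K^n$ decreases none of the norms, and both sides have degree zero. By $(*)$, it is an isometry for every $v$. Hence $A_x=\bigoplus_{i,j}\Hom(L_i,L_j)$, where $\Hom$ denotes the linear maps that decrease none of the $x_v$. In particular $A_x$ contains the $\ell$ projections onto the $L_i$.

If $g\in\Hom(L_i,L_j)$ is nonzero, then
$$0\geq\deg(\operatorname{im}g)\geq\deg(L_i/\ker g)=-\deg(\ker g)\geq0$$
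So the kernel and the image belong to $\mathcal L$, and $g$ is bijective. By $(*)$ it is an isometry, so $g^{-1}\in\Hom(L_j,L_i)$. It follows that $A_x$ is a product of matrix algebras over division algebras.
\end{proof}

\subsection{Counting dimensions}

Let $\G$ be a connected reductive $F$-group. The rational cohomological dimension $\cd$ of any subgroup of a $T$-arithmetic subgroup of $\G(F)$ is at most
\begin{equation}\label{e:vcd}
\sum_{w\mid\infty}\dim\big(\G(F_w)/\text{maximal compact}\big)+\sum_{w\in T}\rank_{F_w}\G-\rank_F\G
\end{equation}
For semisimple groups this is a theorem of Borel--Serre (\cite[Section 11]{BS1}, \cite[Section 6]{BS2}), and for tori it is the unit theorem \cite[Chapter 5]{PR}. The general case follows by passing to the product of the derived group and the connected center.

\begin{lemma}\label{l:count}
Let $\cc$ be a cell of positive dimension such that $\Delta_\cc$ is not contractible, and let $\ell$ be as in Lemma~\ref{l:dichotomy}. Then
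$$\dim\cc+(\ell-1)+\cd\Gamma_\cc<d$$
\end{lemma}

\begin{proof}
Let $x$ be interior to $\cc$, and let $A=A_x$. In characteristic zero, a representation of a semisimple algebra is determined by its character. So the trace $A\to F$ is the character of a unique $n$-dimensional representation $\rho$ of $A\otimes_F\bar F$. As the trace is $F$-valued, $\rho$ is isomorphic to its Galois conjugates. Since $A$ acts faithfully, $\rho$ is therefore faithful on $A\otimes_F\bar F$.

Let $c_1,\dots,c_b$ be the dimensions of the irreducible summands of $\rho$, listed with multiplicity. Since $n-c_i\geq b-1$, the number $p=\frac12\big(n^2-\sum c_i^2\big)$ satisfies
$$p=\frac12\sum_ic_i(n-c_i)\geq\frac{n(b-1)}2$$

We first bound $\dim\cc$. For $v\in S$, suppose $x_v$ is interior to a $j$-simplex of the building $X_v$. The sets $\{w\mid x_v(w)\geq y\}$, for $y\in\R$, are lattices over the valuation ring of $v$. One period of them is a chain
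$$\Lambda_0\supsetneq\Lambda_1\supsetneq\dots\supsetneq\Lambda_j\supsetneq\pi\Lambda_0$$
where $\pi$ is a uniformizer. The algebra $A$ preserves each of these lattices. So $\Lambda_0/\pi\Lambda_0$ is a representation of $A$ over the residue field, of length at least $j+1$. It has the same character as $\rho$, so $j+1\leq b$. Hence
$$\dim\cc\leq s(b-1)$$
In particular $b\geq2$.

Next we bound $\cd\Gamma_\cc$. The ring $A\cap M_n(R)$ spans $A$ over $F$, and its traces lie in $R\cap F=\cO_T$. The trace form is nondegenerate, since $\rho$ is faithful. So this ring is an $\cO_T$-order in $A$, and it contains $\Gamma_\cc$. Let $\G$ be the identity component of the $F$-group of elements of $A$ of determinant one. Then a finite index subgroup of $\Gamma_\cc$ lies in a $T$-arithmetic subgroup of $\G(F)$.

The group $\G$ is reductive, of absolute rank at most $n-1$. The idempotents from Lemma~\ref{l:dichotomy} show that $\rank_F\G\geq\ell-1$. At a complex place, the symmetric space of $\G$ has dimension
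$$\dim\G\leq\sum c_i^2-1=n^2-1-2p$$
At a real place, the Iwasawa decomposition bounds the dimension of the symmetric space by that of a Borel subgroup of $\G$ over $\C$, which is at most
$$\sum\frac{c_i(c_i+1)}2-1=\frac{n(n+1)}2-1-p$$
By (\ref{e:vcd}), we have $\cd\Gamma_\cc\leq d-[F:\Q]\,p-(\ell-1)$. Altogether,
$$\dim\cc+(\ell-1)+\cd\Gamma_\cc\ \leq\ d-(b-1)\Big(\frac{n[F:\Q]}2-s\Big)$$
The right side is less than $d$ because $(n,R)$ is admissible.
\end{proof}

\subsection{Parabolic subgroups contribute nothing}

\begin{lemma}\label{l:vanish}
If $\Gamma_\tau$ is the stabilizer in $\Gamma$ of a simplex $\tau$ of $\Delta$, and $M$ is a free $\Q\Gamma$-module, then $H^j(\Gamma_\tau;M)=0$ for all $j$.
\end{lemma}

\begin{proof}
Let $W$ be a member of the flag $\tau$. The group
$$B=\{\,g\in\Gamma\mid(g-1)K^n\se W\se\ker(g-1)\,\}$$
is abelian. The group $B_\tau=B\cap\Gamma_\tau$ is normal in $\Gamma_\tau$, and in fact $B_\tau=B$, because every member of $\tau$ contains $W$ or is contained in $W$. We claim that $B$ contains a copy of the additive group of $R$. The calculation is Suslin's \cite{Su}.

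Let $\epsilon_1,\dots,\epsilon_n$ be the standard row vectors, and choose a nonzero column $u\in W\cap R^n$. Suppose $z\in R^n$ is a row with $zu=0$ and with some entry $z_l=0$. Putting $u'=u-u_l\epsilon_l^{\top}$, we have
$$1+uz=\big[\,1+u'\epsilon_l\,,\,1+\epsilon_l^{\top}z\,\big]\,\big(1+u_l\epsilon_l^{\top}z\big)\in\Gamma$$
Now take a nonzero row $w\in R^n$ that vanishes on $W$, and an index $k$ with $u_k\neq0$. Then
$$u_kw=\sum_{j\neq k}w_j(u_k\epsilon_j-u_j\epsilon_k)$$
Since $n\geq3$, each summand is a row $z$ of the kind just considered. Hence $1+fu_k\,uw\in B$ for all $f\in R$, which proves the claim.

As $R$ contains a transcendental element, $B$ contains $\Z^q$ for every $q$. The module $M$ is free over $\Q[\Z^q]$, so $H^j(\Z^q;M)=0$ for $j<q$. The Hochschild--Serre spectral sequences for $\Z^q\trianglelefteq B$ and $B\trianglelefteq\Gamma_\tau$ give $H^j(\Gamma_\tau;M)=0$ for $j<q$.
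\end{proof}

For a bounded chain complex $D$ of $\Q\Gamma$-modules, $\Ext^*_\Gamma(D,M)$ denotes hyper-Ext. For $x\in X$, let $D_x$ be the augmented rational chain complex of $\Delta_x$, graded so that a flag with $j\geq0$ members has degree $j$. We define $D_\cc$ in the same way.

\begin{lemma}\label{l:top}
For free $\Q\Gamma$-modules $M$, there is an isomorphism, natural in $M$,
$$H^d(\Gamma;M)\cong\prod_x\Ext^d_{\Gamma_x}(D_x,M)$$
where $x$ runs over representatives for the $\Gamma$-orbits of $0$-cells of $X$.
\end{lemma}

\begin{proof}
If $\cc'$ is a face of $\cc$, then $\Delta_\cc\se\Delta_{\cc'}$ by continuity of degrees. So
$$Z=\bigcup_\cc\ \cc\times\Delta_\cc$$
is a $\Gamma$-invariant subcomplex of $X\times\Delta$. Its fiber over an interior point of a simplex $\tau$ of $\Delta$ is the subcomplex
$$X_\tau=\{\,x\in X\mid\deg_xW\geq0\text{ for all }W\in\tau\,\}$$

On the apartment of $X_v$ given by a basis $(b_i)$, we have
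$$x_v(\omega)=\min_I\Big(v(\omega_I)+\sum_{i\in I}x_v(b_i)\Big)$$
where the $\omega_I$ are the Pl\"ucker coordinates of $W$ in that basis. Thus $\deg_xW$ is concave along geodesics of $X$, and $X_\tau$ is convex. It is also nonempty: take a basis of determinant one such that each member of $\tau$ is spanned by an initial segment, and set $x_v(b_i)=\lambda(n+1-2i)$ for all $v\in S$, with $\lambda$ large. So every $X_\tau$ is contractible, and $Z\to\Delta$ is an isomorphism on homology.

By Lemma~\ref{l:vanish} and Shapiro's lemma, $\Ext^*_\Gamma(C_j(\Delta),M)=0$ for each $j$. Therefore
$$\Ext^*_\Gamma(C_*(Z),M)\cong\Ext^*_\Gamma(C_*(\Delta),M)=0$$
Let $D$ be the mapping cone of the projection $C_*(Z)\to C_*(X)$. Since $X$ is contractible, we obtain
$$H^*(\Gamma;M)\cong\Ext^*_\Gamma(C_*(X),M)\cong\Ext^*_\Gamma(D,M)$$

The complex $D$ has a basis of pairs $(\cc,\tau)$, where $\tau$ is a flag in $\Delta_\cc$ with $j\geq0$ members, and such a pair has degree $\dim\cc+j$. Filter $D$ by $\dim\cc$. The filtration is finite, and its bottom term is $D^0=\bigoplus D_x$, summed over all $0$-cells. By Shapiro's lemma, $\Ext^i_\Gamma(-,M)$ of any other graded piece is a product of groups
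$$\Ext^{\,i-\dim\cc}_{\Gamma_\cc}(D_\cc,M)\qquad\text{with }\dim\cc>0$$
If $\Delta_\cc$ is contractible, then $D_\cc$ is acyclic and this group is zero. Otherwise $D_\cc$ lies in degrees at most $\ell-1$, so the group is zero when $i>\dim\cc+(\ell-1)+\cd\Gamma_\cc$. By Lemma~\ref{l:count}, we conclude that $\Ext^i_\Gamma(D/D^0,M)=0$ for all $i\geq d$. The long exact sequence now gives $\Ext^d_\Gamma(D,M)\cong\Ext^d_\Gamma(D^0,M)$, which is the stated product.
\end{proof}

\subsection{The class at the standard vertex}

We have $A_o=M_n(F)$. Elementary matrices generate $\SL_n(\cO_T)$ \cite{BMS}, so $\Gamma_o=\SL_n(\cO_T)$. The complex $\Delta_o$ is the Tits building of $F^n$. By the Solomon--Tits theorem, the only homology of $D_o$ is the Steinberg module of $\SL_n(F)$, in degree $n-1$. The group $\Gamma_o$ acts on
$$\mathcal E=\Ext^d_{\Gamma_o}(D_o,\Q\Gamma_o)$$
through right multiplication on $\Q\Gamma_o$.

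\begin{lemma}\label{l:vertex}
The functor $\Ext^d_{\Gamma_o}(D_o,-)$ commutes with direct sums, and there is some $\eta\in\mathcal E$ whose stabilizer in $\Gamma_o$ is commensurable with $\SL_n(\cO)$. Moreover $\eta\neq0$.
\end{lemma}

\begin{proof}
Let $\Gamma_1\leq\Gamma_o$ be torsion-free and of finite index. Let $Y$ be the symmetric space of $\SL_n(F\otimes\R)$, and let $Y_T$ be the product of the buildings of $\SL_n(F_w)$ for $w\in T$. We take $Y_T$ to be a point if $T$ is empty. Then $\dim(Y\times Y_T)=d$.

Borel--Serre enlarge $Y$ to a contractible manifold with corners $\bar Y$. The reduced homology of $\partial\bar Y$ is the Steinberg module, in degree $n-2$, and $\Gamma_1$ acts freely on $\bar Y\times Y_T$ with compact triangulable quotient (\cite[Section 8]{BS1}, \cite[Section 6]{BS2}). So the chain complex of the pair $(\bar Y\times Y_T,\partial\bar Y\times Y_T)$ is a finite complex of finitely generated free $\Q\Gamma_1$-modules, and its only homology is the Steinberg module in degree $n-1$. It therefore computes $\Ext^*_{\Gamma_1}(D_o,-)$.

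It follows that $\Ext^d_{\Gamma_1}(D_o,-)$ commutes with direct sums. By transfer, $\Ext^d_{\Gamma_o}(D_o,-)$ is a natural direct summand of this functor, which proves the first claim. Using Shapiro's lemma, we also get $\Gamma_1$-equivariant isomorphisms
$$\mathcal E\cong\Ext^d_{\Gamma_1}(D_o,\Q\Gamma_1)\cong H^d_c(Y\times Y_T;\Q)\cong H_c^{\dim Y_T}(Y_T;\Q)$$
The last one holds because $Y$ is a Euclidean space whose orientation is preserved by the connected group $\SL_n(F\otimes\R)$.

Let $\eta$ be the class of the cochain dual to a chamber $\mathfrak C$ of $Y_T$. It pairs nontrivially with the locally finite fundamental cycle of an apartment exactly when that apartment contains $\mathfrak C$. In particular $\eta\neq0$. Since $Y_T$ is thick, any other chamber is avoided by some apartment containing $\mathfrak C$. So the stabilizer of $\eta$ in $\Gamma_1$ is the stabilizer of $\mathfrak C$, which is commensurable with $\SL_n(\cO)$.
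\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:class}]
Put $\mathcal E_\Gamma=\mathcal E\otimes_{\Q\Gamma_o}\Q\Gamma$. By Lemma~\ref{l:vertex}, for any rational vector space $U$ the factor indexed by $o$ in Lemma~\ref{l:top}, with $M=\Q\Gamma\otimes U$, is $\mathcal E_\Gamma\otimes U$. Projecting to this factor gives a map
$$p_U:H^d(\Gamma;\Q\Gamma\otimes U)\to\mathcal E_\Gamma\otimes U$$
By naturality in $M$, the product decomposition and the map $p_U$ are $\Gamma$-equivariant and natural in $U$. We write $p=p_\Q$.

Let $\xi\in H^d(\Gamma;\Q\Gamma)$ be the class whose component at $o$ is $\eta\otimes1$ and whose other components are zero. Then $\xi$ and $p(\xi)$ have the same stabilizer in $\Gamma$. It is the stabilizer of $\eta$ in $\Gamma_o$, so it is commensurable with $H$.

We claim that for some $r$, every class $\zeta$ with $\zeta|_r=0$ has $p(\zeta)=0$. Suppose not, and for each $r\in\mathbb N$ choose $\zeta_r$ with $\zeta_r|_r=0$ and $p(\zeta_r)\neq0$. After subtracting the coboundary of a finitely supported cochain, we may represent $\zeta_r$ by a cocycle $c_r\in C^d(\Gamma;\Q)$ that vanishes on all tuples of diameter at most $r$. Let $U$ have basis $(u_r)_{r\in\mathbb N}$. On tuples of bounded diameter only finitely many $c_r$ are nonzero, so $c=\sum_rc_ru_r$ is a cocycle in $C^d(\Gamma;U)$. By naturality, the $u_r$-coordinate of $p_U([c])$ is $p(\zeta_r)$. But an element of $\mathcal E_\Gamma\otimes U$ has only finitely many nonzero coordinates. This contradiction proves the claim.

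For this $r$, suppose that $\gamma\in\Gamma$ fixes $\xi|_r$. The claim, applied to $\gamma\xi-\xi$, shows that $\gamma$ fixes $p(\xi)$. Hence $\gamma$ fixes $\xi$.
\end{proof}

\end{document}
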